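# A finite classification of lattice polytopes with a given degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Batyrev and Nill showed that a lattice polytope of degree one is either a Lawrence prism or an iterated pyramid over one exceptional triangle. In this paper, we prove that a classification of this form exists for every degree $s$: a finite list of exceptional polytopes, independent of the dimension, describes all lattice polytopes of degree at most $s$. For $s\ge1$ the members of the list have dimension at most $4s-2$, and the simplices arising from binary simplex codes attain this bound. As an application, we prove the Scott-type inequality $\mathrm{Vol}(P)\le C(s)\,h^*_s$ with $\log\log C(s)$ asymptotically optimal. We also prove analogues of the classification and of Batyrev's boundedness conjecture for all complex projective varieties.

## 1. Introduction

### 1.1. Terminologies

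A *lattice polytope* $P\subset\mathbb R^d$ is the convex hull of finitely many points of $\mathbb Z^d$. Except for faces and Minkowski summands, our polytopes are full-dimensional, and we identify unimodularly equivalent ones. Write
$$\sum_{m\ge0}|mP\cap\mathbb Z^d|\,t^m=\frac{h_0^*+h_1^*t+\dots+h_s^*t^s}{(1-t)^{d+1}},\qquad h_s^*\neq0 .$$
The $h_i^*$ are nonnegative, $h_0^*=1$, and their sum is $\mathrm{Vol}(P)=d!\,\mathrm{vol}(P)$. We call $\deg P=s$ the *degree* and $\operatorname{codeg}P=d+1-s$ the *codegree*. The codegree is the least $m\ge1$ for which $mP$ has an interior lattice point, and this dilate has exactly $h_s^*$ of them. See [BR] for these facts.

The *lattice pyramid* $\mathrm{Pyr}(P)$ is the convex hull of $P\times\{0\}$ and $(0,\dots,0,1)$. It has the same $h_i^*$ as $P$. A point has codegree $1$ and is not regarded as a pyramid.

A *lattice projection* is an affine map $\pi:\mathbb R^d\to\mathbb R^e$ with $\pi(\mathbb Z^d)=\mathbb Z^e$. It sends interior points to interior points, so $\operatorname{codeg}\pi(P)\le\operatorname{codeg}P$.

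**Definition 1.1.** We call $P$ *exceptional* if $\operatorname{codeg}\pi(P)<\operatorname{codeg}P$ for every lattice projection with $e<d$. Let $\mathcal E_s$ be the set of exceptional polytopes of degree $s$ which are not lattice pyramids.

### 1.2. Main Results

Our subject is the following problem.

**Problem 1.2** ([Hig, Problem 1.1]). Classify the lattice polytopes of degree $s$, up to lattice pyramids.

Batyrev and Nill [BN] solved it for $s=1$. For $s=2$, the Gorenstein case is treated in [BJ], and the case of simplices is announced in [Hig]. For general $s$, the closest earlier results are these.

- A simplex of degree $s\geq1$ which is not a lattice pyramid has dimension at most $4s-2$ (Nill [Nil]). Equality holds only for the simplices of binary simplex codes (Higashitani [Hig]). General polytopes satisfy no such bound, as prisms over unimodular simplices show.
- A polytope of degree $s\ge1$ is a Cayley sum of polytopes in dimension at most $(s^2+19s-4)/2$ (Haase, Nill and Payne [HNP]). This condition is necessary but far from sufficient.
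- In each fixed dimension, all but finitely many lattice polytopes without interior lattice points project onto a lower-dimensional one with the same property (Nill and Ziegler [NZ]).

Our first theorem solves Problem 1.2 for every $s$, up to a finite list.

**Theorem 1.3 (Main Result 1).**

(a) *The set $\mathcal E_0$ consists of a point. For $s\ge1$, the set $\mathcal E_s$ is finite and its members have dimension at most $4s-2$.*

(b) *A lattice polytope $P$ has degree at most $s$ if and only if it is a full-dimensional lattice polytope in*
$$\mathrm{Pyr}^m(E)\times\mathbb R^j\qquad\text{for some } m,j\ge0 \text{ and } E\in\mathcal E_t \text{ with } t+j\le s .$$
*One can arrange that $t+j=\deg P$ and that $P$ projects onto $\mathrm{Pyr}^m(E)$.*

For $s=1$ this is the theorem of Batyrev and Nill (Remark 4.2). The bound $4s-2$ is attained when $s$ is a power of $2$, and it is always within $\log_2s$ of the truth (Example 3.2). We do not enumerate $\mathcal E_s$ for $s\ge2$, but the next theorem confines it to an explicit finite set.

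**Theorem 1.4 (Main Result 2).** *Let $P$ be a lattice polytope of degree $s\ge1$ and any dimension, and put $C(s)=(68s)^{200s^22^s}$.*

(a) *If $P$ is exceptional, then $\mathrm{Vol}(P)\le C(s)$.*

(b) *In all cases, $\mathrm{Vol}(P)\le C(s)\,h_s^*$.*

Neither statement holds with a constant below $2^{2^{s-1}}$ (Example 3.3). Hence both optimal constants are $2^{2^{s+O(\log s)}}$.

Batyrev [Bat] conjectured that $\mathrm{Vol}(P)$ is bounded in terms of $s$ and $h_s^*$. This was proved in [HNP], with a bound that grows like $(h_s^*)^{(s^2+19s-4)/2}$ and is doubly exponential in $s^2$. Bounds linear in $h_s^*$ were known for $s=2$ [Sco, Tre] and for polytopes with interior lattice points [Pik].

### 1.3. Projective varieties

Haase, Nill and Payne hoped that the study of the degree would indicate what to expect beyond toric varieties. Our third result is of this kind.

Let $X\subset\mathbb P^N$ be an irreducible complex variety of dimension $d$. Let $\widetilde X$ be a resolution and $L$ the pullback of a hyperplane. For integers $t\ge1$ put
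$$p_X(t)=h^0(\widetilde X,K_{\widetilde X}+tL).$$
This does not depend on the resolution. By Kawamata–Viehweg vanishing it is a polynomial of degree $d$, so
$$\operatorname{codeg}X:=\min\{t\ge1:p_X(t)>0\}\le d+1 .$$
Put $s(X)=d+1-\operatorname{codeg}X$ and $k(X)=p_X(\operatorname{codeg}X)$, and write $\mathrm{Vol}(X)$ for the projective degree. For the toric variety of a very ample polytope $P$, these three numbers are $\deg P$, $h_s^*$ and $\mathrm{Vol}(P)$.

A *fibration* is a dominant rational map $X\dashrightarrow B$ with irreducible general fiber. We write $F$ for the closure of that fiber. Restricting sections gives $\operatorname{codeg}F\le\operatorname{codeg}X$.

**Theorem 1.5 (Main Result 3).** *There are constants $D(s)$ and $D(s,k)$ such that the following hold for every $X$ with $s(X)=s$, in any dimension and with any singularities.*

(a) *There is a fibration $X\dashrightarrow B$ with $\operatorname{codeg}F=\operatorname{codeg}X$ and $\mathrm{Vol}(F)\le D(s)$. In particular, $s(F)+\dim B=s$.*

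(b) *If $k(X)=k$, then $\mathrm{Vol}(X)\le D(s,k)$.*

We do not compute these constants. The following consequence is an analogue, for every regularity, of the del Pezzo–Bertini description of varieties of minimal degree.

**Corollary 1.6.** *If the ideal sheaf of $X$ is $(s+1)$-regular in the sense of Castelnuovo and Mumford, then $X$ has a fibration with $\dim B\le s$ and with $\mathrm{Vol}(F)$ bounded in terms of $s$ alone.*

### 1.4. Organization

Section 2 prepares three tools concerning the cone over a lattice polytope. Section 3 gives the examples for the lower bounds. Section 4 proves Theorems 1.3 and 1.4. Section 5, which is independent of Sections 2–4, proves Theorem 1.5 and Corollary 1.6.

## 2. Cones associated with lattice polytopes

Put $n=d+1$, and identify $P$ with $P\times\{1\}\subset\mathbb R^n$. We use the following notation.

- The *height* $\mathrm{ht}$ is the last coordinate.
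- The cone spanned by $P$ is $\sigma$. Its interior $\sigma^\circ$ consists of the combinations of all vertices of $P$ with positive coefficients.
- For a facet $F$, let $u_F$ be the primitive integral linear form that vanishes on $F$ and is nonnegative on $P$.

Thus $\operatorname{codeg}P$ is the least height of a lattice point in $\sigma^\circ$. Lattice projections are the quotients $\pi$ by rational subspaces of $\ker(\mathrm{ht})$, and $\pi(\sigma^\circ)=\pi(\sigma)^\circ$.

**Lemma 2.1.** *Let $d\ge1$ and $c_F=\mathrm{Vol}(F)/\mathrm{Vol}(P)$. Then*
$$\sum_Fc_Fu_F=\mathrm{ht}\qquad\text{and}\qquad\sum_Fc_F=n-\frac{2\sum_i i\,h_i^*}{\sum_ih_i^*}.$$

*Proof.* Coning the facets from a point $x\in P$ gives $\mathrm{Vol}(P)=\sum_Fu_F(x)\mathrm{Vol}(F)$. This is the first identity. The Ehrhart polynomial is $\sum_ih_i^*\binom{m+d-i}{d}$, so its coefficient of $m^{d-1}$ is $\sum_i(n-2i)h_i^*/(2(d-1)!)$. This coefficient also equals $\sum_F\mathrm{Vol}(F)/(2(d-1)!)$ by [BR, Theorem 5.6]. ∎

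**Lemma 2.2.** *Let $r\ge1$, and let $P_0,\dots,P_r\subset\mathbb R^r$ be lattice polytopes with $\dim\sum_{i\in J}P_i\ge|J|$ for every nonempty $J\subsetneq\{0,\dots,r\}$. Then every $z\in\mathbb R^r$ is congruent modulo $\mathbb Z^r$ to a sum $p_0+\dots+p_r$ with $p_i\in\operatorname{relint}P_i$.*

*Proof.* By Rado's theorem on independent transversals, any $r$ of the polytopes contain linearly independent differences of vertices, one from each. Hence general points $o_i\in\operatorname{relint}P_i$ have the following property:

($*$) For every choice of vertices $v_i\in P_i$, any $r$ of the vectors $o_i-v_i$ are linearly independent.

Indeed, each of the finitely many determinants involved is a nonzero polynomial on $\prod_i\operatorname{aff}(P_i)$.

For $1\le i\le r$, choose vertices $a_i,b_i\in P_i$ with the $b_i-a_i$ independent. Let $\gamma_i$ be the broken line from $a_i$ through $o_i$ to $b_i$. It is a loop in $\mathbb R^r/\mathbb Z^r$. Adding these loops gives a map $(S^1)^r\to\mathbb R^r/\mathbb Z^r$ of topological degree $\det(b_i-a_i)\ne0$, and such a map is surjective.

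Fix a vertex $v_0\in P_0$. By surjectivity, for each $t_0\in[0,1]$ there are vertices $v_1,\dots,v_r$, numbers $t_1,\dots,t_r\in[0,1]$ and $w\in\mathbb Z^r$ with
$$z+w=\sum_{i=0}^r\bigl(v_i+t_i(o_i-v_i)\bigr).$$
Only finitely many tuples $(v_1,\dots,v_r,w)$ can occur. So one tuple has two solutions $(t_i)$ and $(t_i')$ with $t_0\ne t_0'$. By ($*$), $t_i\ne t_i'$ for every $i$. The average of the two solutions has all entries in $(0,1)$ and gives the required points. ∎

Next we find interior lattice points far from the boundary. The use of simultaneous approximation for this purpose goes back to Hensley [Hen]; see also [LZ, Pik]. We apply it at a point minimizing the Koszul–Vinberg characteristic function of $\sigma$.

**Proposition 2.3.** *Let $n\ge2$ and $0\le a<n$, and put $\varepsilon(n,a)=(8n^2)^{-n2^a}$. If $\sigma^\circ$ contains a lattice point of height $n-a$, then it contains such a point $x$ with*
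$$x-\varepsilon(n,a)P\subset\sigma .$$

*Proof.* For $x\in\sigma^\circ$ let $\Phi(x)=\int_{\sigma^\vee}e^{-u(x)}\,du$, where $\sigma^\vee$ is the dual cone. The function $\Phi$ is homogeneous of degree $-n$, and it does not increase when an element of $\sigma$ is added to $x$. Choose $x$ minimizing $\Phi$ among the interior lattice points of height $n-a$.

Fix a vertex $v$, and let $t>0$ be maximal with $z=x-tv\in\sigma$. We must show $t\ge\varepsilon(n,a)$. The point $z$ lies in the cone over a facet $F$ not containing $v$. By Carathéodory's theorem,
$$x=tv+x_1v_1+\dots+x_{n-1}v_{n-1}$$
with $x_i\ge0$ and vertices $v_i$ of $F$.

**(The first step)** The cone $\sigma^\vee$ is a disjoint union of half-lines in the direction $u_F$. Let $\Gamma$ be the set of their initial points. Integrating along the half-lines first gives, for $\tau>0$,
$$\Phi(z+\tau v)=\frac1{\tau\,u_F(v)}\int_\Gamma e^{-u(z+\tau v)}\,d\mu(u),$$
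with a measure $\mu$ independent of $\tau$. Hence $\tau\,\Phi(z+\tau v)$ is non-increasing in $\tau$.

Suppose that $x'=t'v+\sum x_i'v_i$ is a lattice point of height $n-a$, with $t'\ge t$ and all $x_i'\ge\theta x_i$ for some $0<\theta\le1$. Then $x'\in\sigma^\circ$ and
$$\Phi(x')\le\theta^{-n}\Phi\bigl(z+(t'/\theta)v\bigr)\le\theta^{1-n}(t/t')\,\Phi(x).$$
The choice of $x$ therefore gives
$$t\ge\theta^{n-1}t'.\tag{2.1}$$

**(The second step)** If some $x_i\ge1+\frac1{2n}$, apply (2.1) to $x'=x-v_i+v$. This gives $t\ge(2n+1)^{1-n}$, and we are done. So we may assume that all $x_i<1+\frac1{2n}$, and also that $t<\frac1{2n}$.

Arrange $t,x_1,\dots,x_{n-1}$ as $\xi_1\ge\dots\ge\xi_n$, with corresponding vertices $w_1,\dots,w_n$ and with $v=w_{j_0}$. Let $p$ be the number of $\xi_i$ below $\frac1{2n}$. Then $n-a=\sum\xi_i<n-p+\frac12$. Thus $1\le p\le a$ and $j_0>n-p$.

**(The third step)** Let $1\le j<j_0$, and put $\Pi_j=\prod_{i\le j}\frac{\xi_i}{4n}$. By the pigeonhole principle there are integers $m,m_1,\dots,m_j$ with
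$$1\le m\le\prod_{i\le j}\lceil2n/\xi_i\rceil\le\Pi_j^{-1},\qquad|m\xi_i-m_i|<\frac{\xi_i}{2n}.$$
Consider the lattice point $x'=(m+1)x-\sum_{i\le j}m_iw_i$. If it had the same height as $x$, then (2.1) would apply with $\theta=1-\frac1{2n}$ and $t'\ge2t$. This is impossible, since $\theta^{n-1}>\frac12$.

So the two heights differ by at least $1$. On the other hand, they differ by less than $\frac12+mn\xi_{j+1}$. Hence $\xi_{j+1}>\Pi_j/(2n)$, that is,
$$\frac{\Pi_{j+1}}{8n^2}>\Bigl(\frac{\Pi_j}{8n^2}\Bigr)^2 .$$
We have $\Pi_{n-p}/(8n^2)\ge(8n^2)^{-n}$. After at most $a$ squarings we obtain $t\ge\Pi_{j_0}\ge\varepsilon(n,a)$. ∎

## 3. Examples of exceptional simplices

**Lemma 3.1.** *Let $c=\operatorname{codeg}P\ge2$. If every facet of $(c-1)P$ has a lattice point in its relative interior, then $P$ is exceptional.*

*Proof.* Let $\pi$ be a lattice projection with nonzero kernel. Some facet is not parallel to the kernel, and $\pi$ maps its relative interior into the interior of $\pi((c-1)P)$. ∎

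**Example 3.2** (binary simplex codes). We use the simplices of [Hig, Section 5]. Let $2s=2^{u_1}+\dots+2^{u_p}$ be the binary expansion, where $s\ge1$. Let $\mathcal C\subset\{0,1\}^n$ be the direct sum of the binary simplex codes of dimensions $u_i+1$. Then $n=4s-p$, and every nonzero word of the $i$th summand has weight $2^{u_i}$.

With respect to the lattice $\mathbb Z^n+\frac12\mathcal C$, the simplex $\operatorname{conv}(e_1,\dots,e_n)$ has degree $s$ and is not a lattice pyramid. Here the height is the sum of the coordinates.

Given a coordinate $j$, choose a word $w$ that is nonzero in every summand and has $w_j=0$. Then $(1,\dots,1)-\frac12w-e_j$ is a lattice point of height $n-s-1$ in the relative interior of the $j$th facet of the orthant. By Lemma 3.1, $\mathcal E_s$ contains a simplex of dimension $4s-p-1$.

**Example 3.3** (Sylvester simplices, cf. [ZPW]). Let $y_1=2$ and $y_{i+1}=y_1\cdots y_i+1$, and put $M=y_1\cdots y_s$. Then $M\ge2^{2^{s-1}}$ and $\sum_{i\le s}1/y_i=1-1/M$.

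The only interior lattice point of $\operatorname{conv}(0,y_1e_1,\dots,y_se_s)$ is $(1,\dots,1)$. So this simplex has degree $s$, leading coefficient $1$ and normalized volume $M$.

The simplex $T=\operatorname{conv}(0,y_1e_1,\dots,y_se_s,Me_{s+1})$ has no interior lattice point, while $2T$ has one. Thus $\deg T=s$. The points $(1,\dots,1)$ and $(1,\dots,1)-e_j$ lie in the relative interiors of its facets. Hence $T$ is exceptional, and $\mathrm{Vol}(T)=M^2$.

## 4. Proofs of Theorem 1.3 and Theorem 1.4

### 4.1. Key Lemma

The idea of reading off Cayley summands from the large coefficients of a relation among facet normals comes from [DHNP]. We compare these with the small coefficients to find summands that span a small subspace, and we then project along it. Similar projections are used for local $h^*$-polynomials in [KN].

**Lemma 4.1 (Key Lemma).** *Let $P$ have dimension $d\ge1$ and degree $s$, with $d+1\ge4s$. Then $P$ is a lattice pyramid or $P$ is not exceptional.*

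*Proof.* **(The first step)** We claim that $\sum_Fc_F>n/2$ in Lemma 2.1. For $s=0$ the sum is $n$. For $s\ge1$ it exceeds $n-2s\ge n/2$, because $h_0^*=1$.

The nonnegative solutions $(c_F)$ of $\sum c_Fu_F=\mathrm{ht}$ form a polytope. Take a vertex of it that maximizes $\sum c_F$. This gives linearly independent facet forms $u_1,\dots,u_m$ and numbers $c_j>0$ with
$$\sum_{j=1}^mc_ju_j=\mathrm{ht},\qquad\sum_{j=1}^mc_j>\frac n2 .\tag{4.1}$$
Evaluating at a vertex where $u_j\neq0$ shows that $c_j\le1$.

For $0<\tau\le\frac12$, put $I_\tau=\{j:c_j>1-\tau\}$ and $J_\tau=\{j:c_j<\tau\}$. These sets are disjoint, and
$$\int_0^{1/2}\bigl(|I_\tau|-|J_\tau|\bigr)\,d\tau=\sum_j\Bigl(c_j-\frac12\Bigr)>\frac{n-m}2 .$$
So we may fix $\tau$ with $|I_\tau|>|J_\tau|+n-m$.

**(The second step)** Let $i\in I_\tau$, and let $v$ be a vertex with $u_i(v)\ne0$. All $u_j(v)$ are nonnegative integers, so (4.1) forces
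$$u_i(v)=1,\qquad u_j(v)=0\ \text{ for } j\notin J_\tau\cup\{i\}.$$
Let $P_i$ be the convex hull of these vertices. The faces $P_i$, $i\in I_\tau$, are pairwise disjoint, and each $u_j$ with $j\notin J_\tau$ is constant on each of them.

For $I\subset I_\tau$, let $U_I$ be the linear span of the sets $P_i-P_i$ with $i\in I$. Then
$$\dim U_{I_\tau}\le n-(m-|J_\tau|)<|I_\tau| .$$
Choose a minimal nonempty $I\subset I_\tau$ with $\dim U_I<|I|$.

If $I=\{i\}$, then $u_i$ equals $1$ at one vertex and $0$ at all the others, so $P$ is a lattice pyramid. Otherwise, minimality shows that $U=U_I$ has dimension $|I|-1\ge1$. It also shows that lattice translates of the $P_i$, $i\in I$, satisfy the hypothesis of Lemma 2.2 in $U$, with respect to the lattice $U\cap\mathbb Z^n$.

**(The third step)** We show that the projection $\pi$ along $U$ preserves the codegree. An interior lattice point of $\pi(\sigma)$ is the image of some $y\in\sigma^\circ\cap(\mathbb Z^n+U)$. For $i\in I$ the form $u_i$ vanishes on $U$, so $\lambda_i=u_i(y)$ is a positive integer.

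Express $y$ as a positive combination of all vertices, and group the terms:
$$y=y_0+\sum_{i\in I}\lambda_ip_i,\qquad p_i\in\operatorname{relint}P_i .$$
Here $y_0$ is a positive combination of the vertices outside these $P_i$, or zero if there are none. Since $\sum_{i\in I} p_i-y\in\mathbb Z^n+U$, Lemma 2.2 gives $p_i'\in\operatorname{relint}P_i$ such that
$$y'=y+\sum_{i\in I}(p_i'-p_i)=y_0+\sum_{i\in I}\bigl((\lambda_i-1)p_i+p_i'\bigr)$$
is a lattice point. It is a positive combination of all vertices and has the same height as $y$. Hence $\operatorname{codeg}P\le\operatorname{codeg}\pi(P)$, and $P$ is not exceptional. ∎

### 4.2. Proofs of Theorem 1.3 and Theorem 1.4

A projection of $E$ that preserves the codegree extends to one of $\mathrm{Pyr}(E)$. Therefore every exceptional polytope of degree $s$ has the form $\mathrm{Pyr}^m(E)$ with $E\in\mathcal E_s$.

For $s\ge1$, put $\varepsilon=\varepsilon(24s,s)$. Then $\varepsilon^{-1}\le(68s)^{48s2^s}$, so
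$$q!\,(7q^3/\varepsilon)^q\le(68s)^{4s(4+48s2^s)}\le C(s)\qquad\text{for }1\le q\le4s.\tag{4.2}$$
We also use Blichfeldt's theorem: a bounded open set of volume $V$ has a translate containing at least $V$ lattice points.

*Proof of Theorem 1.4 (a).* We follow the strategy of [NZ], using Proposition 2.3. We may assume $P\in\mathcal E_s$, so $d\le4s-2$ by Lemma 4.1. The codegree $c=d+1-s$ is at least $2$, since the projection to a point lowers it.

Suppose $\mathrm{vol}(\varepsilon P)>1$. By Blichfeldt's theorem, $\varepsilon P$ contains a segment $S$ with rational direction and lattice length greater than $1$. Let $\pi$ be the projection along $S$. As $P$ is exceptional, the $d$-dimensional cone $\pi(\sigma)$ has an interior lattice point of height at most $c-1$. Adding vertices, we get one of height $c-1=d-s$.

By Proposition 2.3, there is such a point $x$ with $x-\pi(S)\in\pi(\sigma)$. Then $\sigma\cap\pi^{-1}(x)$ contains a translate of $S$, so it has a lattice point in its relative interior. The line $\pi^{-1}(x)$ meets $\sigma^\circ$, so this lattice point lies in $\sigma^\circ$. Its height is $c-1$, a contradiction.

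Thus $\mathrm{Vol}(P)\le d!\,\varepsilon^{-d}\le C(s)$. ∎

*Proof of Theorem 1.3.* (a) Lemma 4.1 gives the statements about dimension. There are finitely many lattice polytopes of bounded dimension and volume [LZ], so $\mathcal E_s$ is finite by Theorem 1.4 (a).

(b) Among the projections of $P$ that preserve the codegree, take one whose kernel has the largest dimension $j$. Its image is exceptional of degree $t=\deg P-j$, hence equal to $\mathrm{Pyr}^m(E)$ with $E\in\mathcal E_t$.

Conversely, let $P$ be full-dimensional in $\mathrm{Pyr}^m(E)\times\mathbb R^j$. Then $\operatorname{codeg}P\ge\operatorname{codeg}\mathrm{Pyr}^m(E)$, which means $\deg P\le t+j$. ∎

**Remark 4.2** (the case $s=1$). A member of $\mathcal E_1$ has dimension at most $2$ and codegree at least $2$. So it is a polygon without interior lattice points and of lattice width greater than one. The only such polygon is $\operatorname{conv}(0,2e_1,2e_2)$, and it is maximal among polygons without interior lattice points. The case $(t,j)=(0,1)$ gives the Lawrence prisms. We recover the classification in [BN].

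*Proof of Theorem 1.4 (b).* Compose the projection of Theorem 1.3 (b) with the one that collapses $E$ to a point. This maps $P$ onto a unimodular simplex, with a kernel of dimension $q=j+\dim E$, where $s\le q\le4s$.

Put $\ell=n-q$. In suitable coordinates there are lattice polytopes $P_1,\dots,P_\ell\subset\mathbb R^q$ with
$$\sigma=\{(\lambda,x)\in\mathbb R^\ell_{\ge0}\times\mathbb R^q:x\in Q_\lambda\},\qquad Q_\lambda=\sum_i\lambda_iP_i,\qquad\mathrm{ht}=\sum_i\lambda_i .$$
A point $(\lambda,x)$ is interior exactly when all $\lambda_i>0$ and $x$ is interior to $Q_\lambda$. Put $Q=\sum P_i$. The function $\mathrm{vol}(Q_\lambda)$ is a form of degree $q$ in $\lambda$ with nonnegative coefficients. Hence
$$\mathrm{Vol}(P)=\int_{\mathbb R^\ell_{\ge0}}e^{-\sum\lambda_i}\,\mathrm{vol}(Q_\lambda)\,d\lambda\le q!\,\mathrm{vol}(Q).\tag{4.3}$$

**(The first step)** We select a bounded number of summands. Take an interior lattice point $(\lambda,x)$ of height $\ell+q-s$. By the Shapley–Folkman lemma, $x=\sum\lambda_ip_i$, where $p_i\in P_i$ is a vertex for all but at most $q$ indices. Let $I$ be the union of the following four sets of indices.

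1. The at most $q$ indices for which $p_i$ is not a vertex.
2. The at most $q$ indices with $\lambda_i>1$.
3. At most $2q$ indices whose sets $P_i-p_i$ together positively span $\mathbb R^q$. These exist by Steinitz's theorem.
4. At most $q$ indices supplying vectors $g_1,\dots,g_q\in\bigcup_i(P_i-P_i)$ for which $|\det(g_1,\dots,g_q)|$ is maximal.

Consider the cone formed in the same way from the $P_i$ with $i\in I$. It has dimension $|I|+q\le6q\le24s$. By 1–3, the point $\bigl((\lambda_i)_{i\in I},\sum_{i\in I}\lambda_ip_i\bigr)$ is an interior lattice point of this cone, of height $|I|+q-s$. Let $(\lambda',x')$ be the point given by Proposition 2.3 at this height.

For a linear form $u$ on $\mathbb R^q$, put
$$m_i=\min_{P_i}u,\qquad w_i=\max_{P_i}u-m_i,\qquad W=\max_{i\in I}w_i .$$
The form $(\lambda,x)\mapsto u(x)-\sum_{i\in I}\lambda_im_i$ is nonnegative on the cone, and its maximum at height one is $W$. Therefore
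$$u(x')-\sum_{i\in I}\lambda_i'm_i\ge\varepsilon W.\tag{4.4}$$
By 4 and Cramer's rule, every vector of every $P_i-P_i$ is a combination of $g_1,\dots,g_q$ with coefficients in $[-1,1]$. So $w_i\le qW$ for all $i$.

**(The second step)** For $i\notin I$, the centroid $b_i$ of $P_i$ satisfies $u(b_i)-m_i\ge w_i/(q+1)$. Rewrite $\sum_{i\notin I}b_i$ by the Shapley–Folkman lemma, and replace the at most $q$ terms that are not vertices by vertices. We obtain a lattice point $x''\in\sum_{i\notin I}P_i$, independent of $u$. The number $\delta=u(x'')-\sum_{i\notin I}m_i$ is nonnegative and satisfies
$$\sum_{i\notin I}w_i\le(q+1)(\delta+q^2W).$$

Extend $\lambda'$ by $\lambda_i'=1$ for $i\notin I$, so that $\sum\lambda_i'=\operatorname{codeg}P$. Put $x^*=x'+x''$ and $\eta=\varepsilon/(7q^3)$. Since $|I|\le5q$, the inequality (4.4) gives
$$\eta\sum_{i=1}^\ell w_i\le\eta\bigl(7q^3W+(q+1)\delta\bigr)\le\varepsilon W+\delta\le u(x^*)-\min_{Q_{\lambda'}}u .$$
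This holds for every $u$, so $x^*+\eta(Q-Q)\subset Q_{\lambda'}$.

**(The third step)** Some translate of the interior of $\eta Q$ contains at least $\eta^q\mathrm{vol}(Q)$ lattice points. Subtracting one of them from each and adding $x^*$, we get that many interior lattice points of $Q_{\lambda'}$. Hence $h_s^*\ge\eta^q\mathrm{vol}(Q)$. Now (4.3) and (4.2) finish the proof. ∎

## 5. Projective varieties of small adjoint degree $s(X)$

In this section varieties are irreducible. We first treat a fixed dimension, and then reduce to that case by linear sections.

### 5.1. Generic points and successive minima

Fix a countable field of definition $\Bbbk\subset\mathbb C$ for a variety. A point is *generic* if it lies in no proper closed subset defined over $\Bbbk$. Very general points are generic, and any two generic points are conjugate under $\operatorname{Aut}(\mathbb C/\Bbbk)$. We will use the following observation twice.

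**(F)** Suppose that a subvariety $F_x\ni x$ is attached to each generic point $x$, compatibly with conjugation, and that $F_y=F_x$ for very general $y\in F_x$. Then $F_x$ is defined over $\Bbbk(x)$. So $x\mapsto[F_x]$ is a rational map to a Chow variety, and it defines a fibration with fibers $F_x$.

Let $Y$ be smooth and projective of dimension $m$, let $L$ be a nef and big line bundle, and let $x$ be generic. For $t\ge0$, let $Z_t(x)$ be the common zero set of all $\varphi\in H^0(qL)$, $q\ge1$, with $\operatorname{ord}_x\varphi>qt$. The *successive minima* $\epsilon_1\ge\dots\ge\epsilon_m$ of Ambro and Ito are
$$\epsilon_i=\inf\{t:\operatorname{codim}_xZ_t(x)<i\}.$$
We use two published results.

**(A)** (Differentiation lemma; [EKL, Proposition 2.3], [Nak, Lemma 1.3], see also [AI].) If $Z$ is a component of $Z_t(x)$ through $x$, then $\operatorname{ord}_Z\varphi\ge\operatorname{ord}_x\varphi-qt$ for every nonzero $\varphi\in H^0(qL)$.

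**(B)** ([AI].) We have $L^m\le m!\,\epsilon_1\cdots\epsilon_m$.

For the standard properties of multiplier ideals we refer to [Laz, Chapter 9].

### 5.2. Varieties of a fixed dimension

The construction of a fibration from a gap in vanishing orders follows [EKL, HK, Nak]. For canonical systems of large volume, a related lifting of sections from fibers appears in [CJ].

**Proposition 5.1.** *Let $Y_1,Y_2,\dots$ be embedded projective varieties of the same dimension $m\ge1$. After passing to a subsequence, there are fibrations $Y_\nu\dashrightarrow B_\nu$ with fibers $F_\nu$ such that:*

1. *the numbers $\mathrm{Vol}(F_\nu)$ are bounded;*
2. *the fiber through a generic point $x$ contains every subvariety $W\ni x$ with $\mathrm{Vol}(W)\le\mathrm{Vol}(F_\nu)$;*
3. *$\operatorname{codeg}F_\nu=\operatorname{codeg}Y_\nu$;*
4. *either every $B_\nu$ is a point, or $k(Y_\nu)\to\infty$.*

*Proof.* We work on resolutions and drop the index $\nu$. Passing to a subsequence, we find $b\in\{0,\dots,m\}$ and a constant $\alpha\ge1$ such that $\epsilon_i\to\infty$ for $i\le b$ and $\epsilon_i<\alpha$ for $i>b$.

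If $b=0$, then $\mathrm{Vol}(Y)$ is bounded by (B), and we take $B$ to be a point. Assume $b\ge1$, and put $\beta=\epsilon_b/2$. We may assume $\beta>2\alpha$. For $\alpha\le t<\epsilon_b$, the set $Z_t(x)$ has codimension $b$ at $x$. Let $F$ be a component of $Z_\alpha(x)$ through $x$ of codimension $b$. It is a component of each of these $Z_t(x)$.

**(The first step: the volume of $F$)** The set $Z_{\epsilon_i/2}(x)$ has codimension at least $i$ at $x$. So we can successively choose sections $\varphi_i\in H^0(q_iL)$, $1\le i\le b$, with $\operatorname{ord}_x\varphi_i>q_i\epsilon_i/2$, whose divisors meet properly near $x$. By (A), $\operatorname{ord}_F\varphi_i\ge q_i\epsilon_i/4$.

Intersect these divisors one at a time, discarding the components that do not contain $F$. Since $L$ is nef, we get
$$\mathrm{Vol}(F)\prod_{i\le b}(\epsilon_i/4)\le L^m.$$
By (B), $\mathrm{Vol}(F)\le4^b\,m!\,\alpha^{m-b}$.

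**(The second step: the fibration)** For $y\in F$, (A) gives $Z_\beta(y)\subset Z_{\alpha+\beta}(x)$. If $y$ is very general in $F$, then $y$ is generic in $Y$, and $Z_{\alpha+\beta}(x)$ coincides with $F$ near $y$. The subset $Z_\alpha(y)$ of $Z_\beta(y)$ has codimension $b$ at $y$. So both sets coincide with $F$ near $y$.

By conjugation, for every generic $x$ the sets $Z_\alpha(x)$ and $Z_\beta(x)$ coincide near $x$ with a single variety $F_x$. Moreover $F_y=F_x$ for very general $y\in F_x$. By (F) we obtain a fibration, and it satisfies 1.

Let $W\ni x$ have positive dimension and $\mathrm{Vol}(W)<\beta$. If $\varphi\in H^0(qL)$ does not vanish on $W$, then $\operatorname{ord}_x\varphi\le q\,\mathrm{Vol}(W)$ by Bézout's theorem. Hence $W\subset Z_\beta(x)$, and so $W\subset F_x$. As $\beta\to\infty$, this proves 2.

**(The third step: lifting sections)** Fix an integer $j\ge1$. We show that for all large $\nu$,
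$$p_Y(t)\ge j\,p_F(t)\qquad\text{for every }t\ge1 .\tag{5.1}$$
This implies 3 and 4.

After blowing up, the fibration is a morphism $f:Y\to B$ of smooth projective varieties. Put $o=f(x)$. Near $o$, the map $f$ is smooth and its fibers map birationally to their images in projective space. There $\mathcal H=f_*\mathcal O(K_Y+tL)$ is locally free of rank $p_F(t)$ and commutes with base change, by Kawamata–Viehweg vanishing on the fibers.

Choose $q$ such that the sections of $qL$ of order greater than $q\beta$ at $x$ have common zero set $Z_\beta(x)$. Let $\mathfrak a$ be their base ideal, and put
$$\delta=\frac{b+j}{\beta-\alpha},\qquad\mathcal J=\mathcal J(\mathfrak a^{\delta/q}),\qquad\mathcal G=f_*\bigl(\mathcal O(K_Y+tL)\otimes\mathcal J\bigr)\subset\mathcal H .$$
Note that $\delta\to0$. Once $\delta<1$, Nadel vanishing and the Leray spectral sequence give $H^1(B,\mathcal G)=0$. Hence $p_Y(t)\ge h^0(\mathcal H/\mathcal G)$.

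By (A), $(\delta/q)\operatorname{ord}_F\mathfrak a\ge b+j$. Thus $\mathcal J\subset\mathcal I_F^{\,j}$, and so $\mathcal G\subset\mathfrak m_o^j\mathcal H$ near $o$. To obtain (5.1), it remains to show that $\mathcal G=\mathcal H$ at every point $z\ne o$ near $o$.

Since $Z_\beta(x)=F$ near $x$, the ideal $\mathfrak a$ does not vanish identically on $F_z=f^{-1}(z)$. The images of the $F_z$ have bounded dimension and projective degree, so they lie in a bounded family independent of $\nu$. By Noetherian induction on that family, there is a constant $M$ with the following property. Each image of positive dimension has a resolution with a very ample divisor $A$ such that $L\cdot A^{m-b-1}\le M$.

On that resolution every member of $|qL|$ has multiplicity at most $qM$ at every point. So once $\delta M<1$, our restricted linear system, taken with coefficient $\delta/q$, has trivial multiplier ideal there. By the birational transformation rule, every section of $K_{F_z}+tL$ vanishes along $\mathcal J\bigl((\mathfrak a|_{F_z})^{\delta/q}\bigr)$. This also holds trivially when $F_z$ is a point.

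Over a small affine neighborhood of $z$, local coordinates on $B$ give smooth varieties
$$S_0\supset S_1\supset\dots\supset S_b=F_z,$$
where $S_0$ is open in $Y$ and each $S_{i+1}$ is a principal divisor in $S_i$. Let $\mathcal J_i$ be the multiplier ideal of $(\mathfrak a|_{S_i})^{\delta/q}$. The proof of the restriction theorem [Laz, Theorem 9.5.1] gives ideals $\mathcal A_i\subset\mathcal J_i$ and exact sequences
$$0\to\mathcal J_i(-S_{i+1})\to\mathcal A_i\to\mathcal J_{i+1}\to0 .$$
Relative Nadel vanishing gives $H^1\bigl(S_i,\mathcal O(K_{S_i}+tL)\otimes\mathcal J_i\bigr)=0$. So every section of $K_{F_z}+tL$ lifts step by step to a local section of $\mathcal G$. Nakayama's lemma now gives $\mathcal G=\mathcal H$ at $z$. ∎

### 5.3. Linear sections and the proof of Theorem 1.5

Let $\dim X\ge2$, and let $H$ be a general hyperplane. Adjunction and Kawamata–Viehweg vanishing give $p_{X\cap H}(t)=p_X(t+1)-p_X(t)$. If $p_X(1)>0$, then restricting a section of $K+2L$ shows $p_{X\cap H}(1)>0$. Therefore
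$$\operatorname{codeg}(X\cap H)=\max\{1,\operatorname{codeg}X-1\},\qquad k(X\cap H)=k(X)\ \text{ if }\operatorname{codeg}X\ge2.\tag{5.2}$$

**Lemma 5.2.** *Let $H=(H_1,\dots,H_e)$ be a generic tuple of hyperplanes, and put $\Lambda_H=\bigcap H_i$. Suppose that $X\cap\Lambda_H$ has a fibration with fibers of dimension at least $2$ which satisfies property 2 of Proposition 5.1. Then $X$ has a fibration whose fibers have the given fibers as generic linear sections.*

*Proof.* Call a pair $(H,x)$ generic if $H$ is generic and $x$ is generic in $X\cap\Lambda_H$ over $\Bbbk(H)$. All such pairs are conjugate. Let $V$ be the volume of the given fibers. By property 2, each generic pair determines a fiber $F_{H,x}$, namely the largest subvariety of $X\cap\Lambda_H$ through $x$ of volume at most $V$.

Let $\mathcal I$ be the variety of triples $(H,x,y)$ with distinct $x,y\in X\cap\Lambda_H$, where $H$ is now arbitrary. It is a bundle over the complement of the diagonal in $X\times X$. Let $\mathcal R\subset\mathcal I$ be the closure of the set of triples with $(H,x)$ generic and $y\in F_{H,x}$. It is irreducible, and its fiber over a generic pair is $F_{H,x}\setminus\{x\}$.

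We claim that membership in $\mathcal R$ depends only on $(x,y)$. Let $(H,x)$ be generic, and let $H_1'$ be a hyperplane through $x$, generic over $\Bbbk(H,x)$. Put $H'=(H_1',H_2,\dots,H_e)$. Then $(H',x)$ is generic. Since $x$ is a generic point of its fiber, $F_{H,x}\cap H_1'$ is a generic hyperplane section of that fiber. By Bertini's theorem it is irreducible of volume $V$, so it lies in $F_{H',x}$.

Thus $(H',x,y)\in\mathcal R$ for all $y\in F_{H,x}\cap H_1'$ other than $x$. Such pairs $(H_1',y)$ are dense among all pairs with $y\in F_{H,x}\setminus\{x\}$ and $x,y\in H_1'$. Taking closures, we may replace $H_1$ in any triple of $\mathcal R$ by any hyperplane through $x$ and $y$. The same holds for each $H_i$, which proves the claim.

So $\mathcal R$ is the preimage of an irreducible set $R$ of pairs $(x,y)$. For generic $x$, let $G_x$ be the closure of $\{y:(x,y)\in R\}$. It is equidimensional, and $G_x\cap\Lambda_H=F_{H,x}$ for generic $H$ through $x$. Hence $G_x$ is irreducible of dimension $\dim F_{H,x}+e$.

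Let $y$ be very general in $G_x$, and let $H$ be generic through $x$ and $y$. Then $(H,x,y)$ is generic in $\mathcal R$, so $F_{H,y}=F_{H,x}\subset G_x\cap G_y$. If $G_x\ne G_y$, then $G_x\cap G_y\cap\Lambda_H$ would have dimension less than $\dim F_{H,x}$ away from the line through $x$ and $y$. This is impossible, because $\dim F_{H,x}\ge2$.

So $G_y=G_x$, and (F) gives a fibration of $X$. As $x$ is a generic point of its fiber $G_x$, the variety $F_{H,x}$ is a generic linear section of $G_x$. ∎

*Proof of Theorem 1.5.* Suppose that (a) fails. Then there are varieties $X_\nu$ with $s(X_\nu)=s$ which have no codegree-preserving fibration with fibers of volume at most $\nu$. By Proposition 5.1, we may assume $\dim X_\nu>s+2$.

Let $Y_\nu$ be a generic linear section of dimension $s+2$. By (5.2) it has codegree $3$. The fibers $F_\nu$ given by Proposition 5.1 then have codegree $3$, hence dimension at least $2$. Lemma 5.2 extends the fibrations to $X_\nu$. The new fibers have the bounded volumes $\mathrm{Vol}(F_\nu)$, and by (5.2) they have the same codegree as $X_\nu$. This is a contradiction.

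Suppose that (b) fails. Then there is a sequence with $s$ and $k$ fixed and $\mathrm{Vol}(X_\nu)\to\infty$. By (5.2), we may take linear sections and assume that all $X_\nu$ have the same dimension, at most $s+2$. This contradicts properties 1 and 4 of Proposition 5.1. ∎

*Proof of Corollary 1.6.* Let $d=\dim X$. The sheaf $\mathcal O_X$ is $s$-regular, so $H^d(\mathcal O_X(-t))=0$ for $1\le t\le d-s$. By duality, $H^0(\omega_X(t))=0$ for these $t$, where $\omega_X$ is the dualizing sheaf. The direct image of $\omega_{\widetilde X}$ is a subsheaf of $\omega_X$. Hence $s(X)\le s$, and Theorem 1.5 (a) applies. ∎
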